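\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Non-smooth conjugacies of Anosov flows]{Classification of non-smooth conjugacies between 3-dimensional Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all transitive $C^\infty$ Anosov flows in dimension $3$ which admit a non-smooth conjugacy to a $C^\infty$ Anosov flow. Up to finite covers, they are the constant roof suspensions and two explicit families on quotients of $\widetilde{\PSL}_2(\R)$. We also classify the smooth transitive flows with a Lipschitz strong stable foliation. This answers questions of Gogolev, Leguil and Rodriguez Hertz. Finally, we extend their rigidity trichotomy to $C^r$ flows for every $r>2$, with no pinching assumption.
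\end{abstract}

\maketitle
\tableofcontents

\section{Overview}

A flow $X^t$ on a closed manifold is \emph{Anosov} when its derivative preserves a splitting $E^s\oplus\R X\oplus E^u$, contracts $E^s$ and expands $E^u$ at uniform exponential rates. It is \emph{conservative} if it preserves a volume, and \emph{dissipative} otherwise. We study \emph{conjugacies} between transitive Anosov flows on closed connected $3$-manifolds, that is, homeomorphisms $\Phi$ with $\Phi\circ X^t=Y^t\circ\Phi$.

A conjugacy preserves the period $T_\gamma$ of each periodic orbit $\gamma$. To be smooth it must also preserve the multipliers $\mu_\gamma<1<\lambda_\gamma$. For conservative flows other than constant roof suspensions this is automatic~\cite{GRH}. For dissipative flows, Gogolev, Leguil and Rodriguez Hertz~\cite{GLRH} proved smoothness outside two cases: one of the strong foliations is $C^1$, or $\Phi$ swaps the positive and negative SRB measures. They asked what happens in these cases. We show that both are confined to flows of algebraic origin.

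Call \emph{homogeneous} the flow of the diagonal subgroup on a compact quotient $\Gamma\backslash\widetilde{\PSL}_2(\R)$. Put $r_*=r$ for $r\notin\mathbb N$, including $r=\infty$, and $r_*=(r-1)+\mathrm{Lip}$ for $r\in\mathbb N$. We assume that $E^s$ and $E^u$ are oriented. This holds on a finite cover, and passing to the cover does not affect the regularity of $\Phi$.

\begin{theoalph}\label{A}
There is an absolute constant $r_0$ with the following property. Let $X^t$, $Y^t$ be transitive $C^r$ Anosov flows on $3$-manifolds, $r_0\le r\le\infty$, and let $\Phi$ be a conjugacy which is not $C^{r_*}$. Then either both flows are constant roof suspensions, or both are orbit equivalent to a homogeneous flow. In either case there are $a,b\in\R$ and a closed $1$-form $\omega$ such that
\begin{equation}\label{rel}
T_\gamma=a\log\lambda_\gamma-b\log\mu_\gamma+\int_\gamma\omega
\qquad\text{for all periodic orbits $\gamma$ of $X^t$.}
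\end{equation}
\end{theoalph}

Call a $C^\infty$ Anosov flow \emph{rigid} if every conjugacy from it to a $C^\infty$ Anosov flow is $C^\infty$. The next statement needs no orientability assumption.

\begin{coralph}\label{B}
Let $M$ be a closed $3$-manifold.
\begin{enumerate}
\item If no finite cover of $M$ is a torus bundle or is Seifert fibered, for instance if $M$ is hyperbolic, then every transitive $C^\infty$ Anosov flow on $M$ is rigid.
\item For every $M$, the rigid flows contain a $C^1$-open and $C^\infty$-dense set of transitive $C^\infty$ Anosov vector fields.
\end{enumerate}
\end{coralph}

The second item makes the local rigidity theorem~\cite[Theorem~C]{GLRH} global. The exact list of non-rigid flows is given in Theorem~\ref{C} below.

\section{Detailed statements of results}

\subsection{The rigidity problem and prior results}

We write $W^s,W^u$ for the strong foliations, $W^{cs},W^{cu}$ for the weak ones, and $m^+,m^-$ for the SRB measures of $X^t$ and of $X^{-t}$. A conjugacy \emph{swaps the SRB measures} if $\Phi_*m_X^\pm=m_Y^\mp$. We use two earlier rigidity theorems for transitive flows in dimension $3$.

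\begin{theorem}[De la Llave--Moriy\'on, Pollicott~\cite{LM,dlL,Po}]\label{dll}
A conjugacy between $C^r$ Anosov flows, $r>1$, which preserves both multipliers of all periodic orbits is $C^{r_*}$.
\end{theorem}

\begin{theorem}[Gogolev--Rodriguez Hertz~\cite{GRH}]\label{grh}
A conjugacy between conservative $C^r$ Anosov flows, $r>2$, is $C^{r_*}$ unless both flows are constant roof suspensions.
\end{theorem}

The trichotomy quoted in the overview is~\cite[Theorem~E]{GLRH}. It requires $r\ge3$ and that both flows be $(r-1)$-pinched. Gu and Shi~\cite{GS} later studied flows with a $C^1$ strong unstable foliation. They proved that a conjugacy between two such flows is smooth along stable leaves, except for constant roof suspensions. They also proved that, among $C^{1+\text{H\"older}}$ flows, the unstable Jacobian can be prescribed freely within such a conjugacy class. This leaves open which \emph{smooth} flows have a $C^1$ strong foliation, and which admit a swapping conjugacy.

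\subsection{The classification}

Let $H$ generate a homogeneous flow, and let $N$ generate its stable or its unstable horocycle flow.

\begin{definition}
A $C^\infty$ flow is \emph{horocyclic} if it is $C^\infty$ conjugate to the flow of
$$
\frac{Z}{a+\omega(Z)},\qquad Z=H+\rho N,
$$
where $\rho$ is a smooth function, $Z$ is Anosov, $a\in\R$, and $\omega$ is a smooth closed $1$-form with $a+\omega(Z)>0$. A $C^\infty$ Anosov flow is \emph{quasi-Fuchsian} if it is dissipative and both weak foliations are $C^\infty$.
\end{definition}

Vector fields of the form $H+\rho N$ appear in~\cite[Section~9.1]{GLRH}; see also~\cite{As}. Ghys constructed quasi-Fuchsian flows from pairs of hyperbolic metrics on a surface~\cite{Gh1}. He proved that there are no others, up to finite covers and smooth orbit equivalence~\cite[Theorem~4.6]{Gh2}.

\begin{theoalph}\label{C}
A transitive $C^\infty$ Anosov flow on a $3$-manifold fails to be rigid if and only if it is of one of the following mutually exclusive types:
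\begin{enumerate}
\item a constant roof suspension;
\item a horocyclic flow;
\item a quasi-Fuchsian flow satisfying~\eqref{rel} with $ab\neq0$.
\end{enumerate}
Two flows related by a non-smooth conjugacy are of the same type. In the third case the conjugacy swaps the SRB measures.
\end{theoalph}

Flows of the third type exist and have no Lipschitz strong foliation (Section~\ref{sec ex}). Thus swapping is exceptional, but it does not force a $C^1$ strong foliation. For smooth flows this settles Question~2.7 of~\cite{GLRH}, and the classification and regularity parts of Question~2.8. Swapping pairs of quasi-Fuchsian flows were first found by Ceki\'c and Paternain; see~\cite{CP2} and~\cite[Section~9.3]{GLRH}.

The next theorem answers~\cite[Question~2.9]{GLRH} for smooth flows. A foliation is called \emph{Lipschitz} if its local holonomies are uniformly Lipschitz.

\begin{theoalph}\label{D}
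The foliation $W^s$ of a transitive $C^\infty$ Anosov flow on a $3$-manifold is Lipschitz if and only if the flow is a constant roof suspension, a contact flow, or a horocyclic flow with $N$ stable. In the last case $E^s$ is $C^\infty$.
\end{theoalph}

\subsection{Main technical result}

\begin{theoalph}\label{E}
Let $\Phi$ be a conjugacy between transitive $C^r$ Anosov flows $X^t,Y^t$ on $3$-manifolds, $r>2$, which are not constant roof suspensions. Then exactly one of the following holds.
\begin{enumerate}
\item None of the four strong foliations is Lipschitz, and $\Phi$ is $C^{r_*}$ or swaps the SRB measures.
\item Each flow has a strong foliation of class $C^{1+\eps}$, $\eps>0$. If $W^s_X$ is $C^1$, then either $W^s_Y$ is $C^1$ and $\Phi_*m_X^+=m_Y^+$, or $W^u_Y$ is $C^1$ and $\Phi_*m_X^+=m_Y^-$. The symmetric statement holds for $W^u_X$.
\end{enumerate}
\end{theoalph}

This contains~\cite[Theorem~E]{GLRH} and removes its pinching hypothesis. It also confirms two expectations stated there: that $r>2$ suffices, and that mild dissipativity is not needed in~\cite[Addendum~F]{GLRH}.

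\subsection{Further questions}

We do not know the optimal $r_0$. By~\cite{GS}, Theorem~\ref{A} is false for $C^{1+\text{H\"older}}$ flows. For $2<r<r_0$ we prove only Theorem~\ref{E}. Transitivity cannot be dropped (Section~\ref{sec nt}), and we do not classify the non-transitive exceptions.

\subsection{Structure of the paper}

Section~\ref{sec back} introduces the temporal distance of a function. Section~\ref{sec first} gives its first order asymptotics at a periodic orbit, and Section~\ref{sec dich} proves Theorem~\ref{E}. Section~\ref{sec second} computes the second order terms. The mixed term couples the temporal distance to the slopes of the weak foliations, and Section~\ref{sec proofs} deduces the classification from it. Section~\ref{sec ex} shows that every listed flow is non-rigid.

Several ideas come from earlier work. Reading multipliers from asymptotics at a periodic orbit is the method of~\cite{GRH,GLRH}, and our first order coefficient is a version of the templates of~\cite{TZ}. Expansions of periods and of multipliers were compared for conservative flows in~\cite{DLVY} and, to higher order, in~\cite{Go}. The functionals of Section~\ref{sec back} are those of~\cite{KK,GRH2}. One-forms whose differential is an invariant measure appear in~\cite{CP1,Ma}. The passage from projective weak foliations to homogeneous flows goes back to~\cite{Gh1,Gh2,Ba}.

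\section{Background on temporal distances and SRB measures}\label{sec back}

\subsection{Notation}

From now on flows are transitive Anosov flows in dimension $3$ generated by $C^r$ vector fields, $r>2$. Every $C^r$ flow is $C^r$ conjugate to one with a $C^r$ generator~\cite{Hart}. Each statement has a time-reversed version, which we use freely. We identify orbits and invariant measures of conjugate flows, and transport orientations by $\Phi$.

The weak distributions are $C^{1+\eps}$ for some $0<\eps<\min(1,r-2)$~\cite{Ha}, and the weak leaves are dense. The strong leaves carry flow-invariant affine structures, which are uniformly $C^r$ and depend continuously on the point~\cite{KL}.

For an invariant probability measure $m$, let $\chi^u(m),\chi^s(m)>0$ be the absolute values of the Lyapunov exponents. These are continuous affine functions of $m$, and periodic measures are dense~\cite{Si}. We recall the following from~\cite{BR,LS}. The entropy satisfies $h(m)\le\chi^u(m)$, with equality only for $m=m^+$. The same holds for $\chi^s$ and $m^-$. The flow is conservative if and only if $m^+=m^-$, if and only if $\chi^u\equiv\chi^s$. Hence for a dissipative flow
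\begin{equation}\label{diss}
\chi^u(m^+)<\chi^s(m^+),\qquad \chi^u(m^-)>\chi^s(m^-).
\end{equation}
For conjugate flows, $m_X^+=m_Y^+$ if and only if $\chi_X^u\equiv\chi_Y^u$, and similarly for the other pairs of signs.

Choose smooth vector fields $S_0,U_0$ close to $E^s,E^u$. Let $U=U_0+\tau S_0$ be tangent to $E^{cu}$, and define
$$
[X,U]\equiv-\psi^uU \pmod X,\qquad \psi^s=\psi^u-\dv X .
$$
These are $C^1$ functions, with $\int\psi^u\,dm=\chi^u(m)$ and $\int\psi^s\,dm=\chi^s(m)$.

\begin{lemma}\label{leafwise}
If $r\ge6$, then $d\tau$ and $d\psi^u$ are uniformly $C^3$ along weak unstable leaves.
\end{lemma}

\begin{proof}
Write $[X,U_0]\equiv a_{11}U_0+a_{12}S_0$ and $[X,S_0]\equiv a_{21}U_0+a_{22}S_0$ modulo $X$. Invariance of $E^{cu}$ gives
$$
\psi^u=-a_{11}-\tau a_{21},\qquad X\tau=-a_{12}+(a_{11}-a_{22})\tau+a_{21}\tau^2 .
$$
The leaves are $C^r$, so only $v=S_0\tau$ is in question. Differentiating the second equation gives $Xv=-\psi^uv+b$, with $b$ uniformly $C^3$ along the leaves. Thus
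$$
v=\int_{-\infty}^0\exp\Big(-\int_t^0\psi^u\circ X^\sigma d\sigma\Big)\,b\circ X^t\,dt,
$$
and this integral converges together with three leafwise derivatives.
\end{proof}

\subsection{The temporal distance of a function}

For $\phi\in C^1(M)$ define a continuous $1$-form $\theta_\phi$ by $\theta_\phi(X)=\phi$ and
$$
\theta_\phi|_{E^s}=-\int_0^\infty d(\phi\circ X^t)\,dt,\qquad
\theta_\phi|_{E^u}=\int_{-\infty}^0 d(\phi\circ X^t)\,dt .
$$
It satisfies
\begin{equation}\label{inv}
(X^t)^*\theta_\phi-\theta_\phi=d\int_0^t\phi\circ X^\sigma\,d\sigma .
\end{equation}
Its integral along a strong stable arc from $q$ to $q'$ is $\int_0^\infty[\phi(X^tq)-\phi(X^tq')]\,dt$, and similarly along strong unstable arcs. It is closed on every weak leaf.

A \emph{rectangle} $R=I\times J$ is a small region in a transversal bounded by two weak stable and two weak unstable leaves. Here $I$ is the stable side. Put
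$$
\Delta_\phi(R)=\int_{\partial R}\theta_\phi .
$$
This is additive in $R$ and unchanged when $R$ slides along orbits. For $\phi=1$ it is the usual temporal distance. We may compute it on a loop made of strong arcs and one orbit segment. Hence, by the Livshits theorem, if $C^1$ functions $\phi,\tilde\phi$ have equal integrals over corresponding periodic orbits of conjugate flows, then $\Delta_\phi(R)=\Delta_{\tilde\phi}(\Phi R)$.

Locally $m^\pm=\nu^\pm\times dt$, where $\nu^\pm$ are measures on transversals. We call $m^\pm$ \emph{null-homologous} if $\int\omega(X)\,dm^\pm=0$ for every closed $1$-form $\omega$.

\begin{lemma}\label{stokes}
Assume that $\Delta_\phi=l\nu^+$ with $l\in\R$. Then $d\theta_\phi=l\,\iota_Xm^+$ as currents. If $l\ne0$, then $m^+$ is null-homologous. If $l=0$, then $\phi=\omega(X)+Xf$ with $\omega$ smooth and closed and $f\in C^1$.
\end{lemma}

\begin{proof}
Take a $C^1$ chart $(\xi,\eta,t)$ in which $X=\partial_t$ and the weak leaves are coordinate planes. The circulation of $\theta_\phi$ is $l\nu^+(R)$ around horizontal coordinate rectangles $R$, and zero around vertical ones. Therefore
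$$
\int\theta_\phi\wedge dg\wedge df=l\int g\,Xf\,dm^+
$$
for $f,g$ smooth in the chart, $g$ compactly supported. By approximation this holds for $f,g\in C^1$, which gives the first claim. Take for $f$ local primitives of $\omega$ and for $g$ the members of a partition of unity. Summing gives $l\int\omega(X)\,dm^+=0$. If $l=0$, then $\theta_\phi$ is closed and continuous, so $\theta_\phi=\omega+df$.
\end{proof}

In particular, $\Delta_1\equiv0$ means that $E^s$ and $E^u$ are jointly integrable. By Plante~\cite{Pl}, this characterizes constant roof suspensions.

\subsection{Product coordinates}

Fix a point $q$ and a smooth transversal $\Sigma\ni q$. Let $\xi$ be constant on local weak unstable leaves and affine on $W^s(q)$. Let $\eta$ be constant on local weak stable leaves and affine on $W^u(q)$. Both vanish at $q$, and $(\xi,\eta)$ is a $C^1$ chart of $\Sigma$. The vector field $\partial_\xi$ is uniformly Lipschitz in $\eta$, because the weak distributions are $C^1$. We write $\Delta_\phi(\xi,\eta)$ and $\nu^\pm(\xi,\eta)$ for the signed values on $[0,\xi]\times[0,\eta]$.

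Let $\ell(\xi,\cdot)$ be the affine coordinate on the unstable leaf labelled $\xi$, normalized by $\ell(\xi,0)=0$ and $\partial_\eta\ell(\xi,0)=1$. It is uniformly $C^{1+\eps}$ in $\eta$, and $\ell(0,\eta)=\eta$. The unstable conditionals of $m^+$ are the affine lengths, so
\begin{equation}\label{srb}
\nu^+(\xi,\eta)=\int_0^\xi\ell(s,\eta)\,d\beta(s).
\end{equation}
Here $\beta(0)=0$, and $\beta$ is continuous and strictly increasing because $m^+$ is a Gibbs measure. We also have
\begin{equation}\label{cross}
\Delta_{\psi^u}(\xi,\eta)=-\log\partial_\eta\ell(\xi,\eta).
\end{equation}
Indeed, the infinite product formula for the Jacobian of the stable holonomy says that $-\log d\eta(U)$ is a primitive of $\theta_{\psi^u}$ on weak stable leaves. The one for the affine structure says that $-\log d\ell(U)$ is a primitive on weak unstable leaves. These primitives differ by $\log\partial_\eta\ell$, which vanishes on both axes. Adding the four sides gives~\eqref{cross}.

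\section{First order asymptotic formula}\label{sec first}

Call $\phi\in C^1(M)$ \emph{admissible} if $d\phi$ is uniformly $C^{1+\eps}$ along weak unstable leaves. Constants are admissible. If $r\ge6$, so are $\dv X$, $\psi^u$ and $\psi^s$. Fix a $C^{1+\eps}$ vector field $S$ which spans $E^{cs}$ together with $X$.

\subsection{From one periodic orbit to all rectangles}

\begin{proposition}\label{boot}
Let $\phi$ be admissible. Each of the following conditions implies the next.
\begin{enumerate}
\item For some periodic point $p$, the function $\theta_\phi(S)$ is $C^{1+\eps}$ along a $C^r$ curve through $p$ in $W^{cu}(p)$ transverse to the flow.
\item $|\Delta_\phi(I\times J)|\le C|J|$ for all rectangles.
\item $\Delta_\phi=l\nu^+$ for some $l\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)\Rightarrow(2)$. Put $\zeta=\theta_\phi(S)$. By~\eqref{inv}, $\zeta$ is uniformly Lipschitz along orbits and is $C^{1+\eps}$ on the whole leaf $W^{cu}(p)$. Write $DX^1S\equiv j\cdot S\circ X^1$ modulo $X$. Then~\eqref{inv} also gives
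$$
\zeta=(\zeta/j)\circ X^{-1}+b,
$$
where $j$ and $b$ are uniformly $C^{1+\eps}$ along unstable leaves.

Use an adapted metric. Let $\mu_n(q)$ and $\lambda_n(q)$ be the contraction and the expansion along the orbit segment from $X^{-n}q$ to $q$. Let $\sigma_q\colon\R\to W^u(q)$ be the affine parametrization with unit speed at $\sigma_q(0)=q$, and set
$$
\zeta_q(\eta)=\zeta(\sigma_q(\eta))\prod_{k\ge1}\frac{j(X^{-k}\sigma_q(\eta))}{j(X^{-k}q)} .
$$
The product and its inverse are uniformly $C^{1+\eps}$ on $[-1,1]$. We obtain
$$
\zeta_q(\eta)=j(X^{-1}q)^{-1}\,\zeta_{X^{-1}q}\big(\eta/\lambda_1(q)\big)+b_q(\eta),
$$
with $b_q$ uniformly $C^{1+\eps}$. Let $[f]\in[0,\infty]$ denote the $\eps$-H\"older seminorm of $f'$ on $[-1,1]$. Put $Q_n=\mu_n^{-1}\lambda_n^{-1-\eps}$ and $Q=\sum_{n\ge0}Q_n$. Iterating,
\begin{equation}\label{iter}
[\zeta_q]\le C\sum_{k<n}Q_k(q)+CQ_n(q)\,[\zeta_{X^{-n}q}].
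\end{equation}

The leaf $W^{cu}(p)$ is dense, so a compact part $\mathcal D$ of it meets every local strong stable manifold. The seminorm $[\zeta_q]$ is bounded for $q\in\mathcal D$. Given any $q\in M$, choose $q_n$ with $X^{-n}q_n\in\mathcal D\cap W^s_{\rm loc}(X^{-n}q)$. Then $q_n\to q$, and bounded distortion gives $Q_k(q_n)\le CQ_k(q)$ for $k\le n$. By~\eqref{iter}, $[\zeta_{q_n}]\le CQ(q)$. Since $\zeta_{q_n}\to\zeta_q$ uniformly, $[\zeta_q]\le CQ(q)$. As $\zeta$ is bounded and $Q\ge1$, the Lipschitz constant of $\zeta$ on $W^{cu}_{\rm loc}(q)$ is at most $CQ(q)$.

Without pinching, $Q$ may be unbounded. However, $Q_n\le C\lambda_n^{-\eps}|\det DX^{-n}|$, and $|\det DX^{-n}|$ has integral $\mathrm{vol}(M)$. Thus $Q$ is integrable on $M$. It has bounded distortion along local weak unstable leaves, so $\int_IQ\,d\xi\le C$ for every local stable arc $I$.

The unstable sides of $I\times J$ contribute $O(|J|)$ to $\Delta_\phi$. If $J=[\eta_0,\eta_1]$, the stable sides contribute
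$$
\int_I\big[\theta_\phi(\partial_\xi)(\xi,\eta_0)-\theta_\phi(\partial_\xi)(\xi,\eta_1)\big]\,d\xi .
$$
Since $\partial_\xi$ is Lipschitz in $\eta$, this is at most $C|J|\int_IQ\,d\xi\le C|J|$ in absolute value.

$(2)\Rightarrow(3)$. Flow a rectangle backwards until its stable side has a fixed small length. This changes neither $\Delta_\phi$ nor $\nu^+$. For such rectangles $\nu^+(I\times J)\ge c|J|$, by~\eqref{srb} and full support. Thus $|\Delta_\phi|\le C\nu^+$ on all rectangles. So $\Delta_\phi$ extends to a signed measure with bounded density relative to $\nu^+$. The density is flow-invariant, hence constant by ergodicity.
\end{proof}

\begin{corollary}\label{lip}
The following are equivalent: $W^s$ is Lipschitz; $\Delta_1\in\R\nu^+$; $W^s$ is $C^{1+\eps}$.
\end{corollary}

\begin{proof}
Parametrize local weak unstable leaves by the affine coordinate of a strong leaf and by time. The holonomy of $W^s$ then reads
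$$
(\eta,t)\mapsto\big(\ell(\xi,\eta),\,t\pm\Delta_1(\xi,\eta)\big).
$$
If it is Lipschitz, Proposition~\ref{boot} gives $\Delta_1\in\R\nu^+$. In that case it is uniformly $C^{1+\eps}$ by~\eqref{srb}, and then so is the foliation~\cite[Section~6]{PSW}.
\end{proof}

\subsection{Asymptotics at a periodic point}

Let $p$ be periodic with multipliers $\mu<1<\lambda$. In product coordinates at $p$, the return map is $L(\xi,\eta)=(\mu\xi,\lambda\eta)$. From now on we write
$$
x=\mu^n,\qquad y=\lambda^{-n},\qquad
\Delta^n_\phi(\xi,\eta)=\Delta_\phi(x\xi,\eta)=\Delta_\phi(\xi,y\eta),
$$
for small $\xi,\eta$. Let $\bar\phi$ be the integral of $\phi$ up to the first return to $\Sigma$. By~\eqref{inv}, on $\Sigma$ we have
\begin{equation}\label{ret}
L^*\theta_\phi-\theta_\phi=d\bar\phi .
\end{equation}

\begin{proposition}\label{first}
Let $\phi$ be admissible. Then $|\Delta^n_\phi|\le Cn\max(x,y)$. If $\mu\lambda>1$, then
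$$
\Delta^n_\phi(\xi,\eta)=-x\,\xi A_\phi(\eta)+o(x)
$$
for a continuous function $A_\phi$. If moreover $A_\phi$ vanishes near $0$, then $\Delta_\phi\in\R\nu^+$.
\end{proposition}

\begin{proof}
Move the unstable sides of $[0,x\xi]\times[0,\eta]$ back $n$ times, using~\eqref{ret}. This gives
\begin{align*}
\Delta_\phi^n={}&\int_0^{x\xi}\big[\theta_\phi(\partial_\xi)(s,0)-\theta_\phi(\partial_\xi)(s,\eta)\big]\,ds\\
&+\sum_{k=1}^n\int_0^{\mu^{n-k}\xi}\big[\partial_\xi\bar\phi(s,\lambda^{-k}\eta)-\partial_\xi\bar\phi(s,0)\big]\,ds+O(y).
\end{align*}
The function $\partial_\xi\bar\phi$ is Lipschitz in $\eta$, so the $k$-th summand is $O(\mu^{n-k}\lambda^{-k})$. The first claim follows. If $\mu\lambda>1$, dominated convergence gives the second claim with
$$
A_\phi(\eta)=g(\eta)-g(0)-\sum_{k\ge1}\mu^{-k}\big[G(\lambda^{-k}\eta)-G(0)\big],
$$
where $g=\theta_\phi(\partial_\xi)(0,\cdot)$ and $G=\partial_\xi\bar\phi(0,\cdot)$.

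Along the unstable axis $\partial_\xi$ is $C^{1+\eps}$: it is a $C^{1+\eps}$ vector field multiplied by an infinite product as in the preceding proof. Hence $G$ is $C^{1+\eps}$, and so is the series, because $\mu\lambda>1$. If $A_\phi$ vanishes near $0$, then $g$ is $C^{1+\eps}$ there, and Proposition~\ref{boot} applies.
\end{proof}

\section{A dichotomy: proof of Theorem~\ref{E}}\label{sec dich}

Here $\Delta_1\not\equiv0$. Call a flow \emph{special} if $\Delta_1$ is a nonzero multiple of $\nu^+$ or of $\nu^-$. By Corollary~\ref{lip}, this means that a strong foliation is Lipschitz, or equivalently $C^{1+\eps}$. For a periodic orbit $\gamma$ put
$$
\varrho(\gamma)=-\frac1{T_\gamma}\,\sup_{\xi,\eta}\,\limsup_{n\to\infty}\frac1n\log|\Delta_1^n(\xi,\eta)| .
$$
By $L$-invariance, this does not depend on the small neighborhood over which $(\xi,\eta)$ ranges. It is therefore a conjugacy invariant. Proposition~\ref{first}, its time reversal and~\eqref{srb} give three properties:
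\begin{itemize}
\item $\varrho\ge\min(\chi^u,\chi^s)$ for every flow;
\item $\varrho=\chi^u$ if $\Delta_1=l\nu^+$ with $l\neq0$;
\item $\varrho=\min(\chi^u,\chi^s)$ wherever $\chi^u\ne\chi^s$, if the flow is not special.
\end{itemize}
For a dissipative flow the set $\{\chi^u\neq\chi^s\}$ is open and dense in the space of invariant measures. The relations below, first obtained on periodic measures, therefore hold on all invariant measures.

\smallskip\noindent\textbf{Case 1: one of the flows is special.}
By symmetry assume that $\Delta_1=l\nu_X^+$. We claim that $Y^t$ is special.

If $Y^t$ is conservative, then $\chi_X^u\ge\chi_Y^u$. At $m_X^+$ we get $h=\chi_X^u\ge\chi_Y^u\ge h$. Hence $m_X^+=m_Y^+$, and $Y^t$ is special.

If $Y^t$ were dissipative and not special, we would have $\chi_X^u=\min(\chi_Y^u,\chi_Y^s)$. This is impossible, since by~\eqref{diss} the right side is not affine.

So $\nu_X^+$ is proportional to $\nu_Y^+$ or to $\nu_Y^-$, and the corresponding probability measures coincide. With Corollary~\ref{lip}, this is the second alternative.

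\smallskip\noindent\textbf{Case 2: neither flow is special.}
If both are conservative, apply Theorem~\ref{grh}.

Suppose that $X^t$ is conservative and $Y^t$ is dissipative. Then $\min(\chi_Y^u,\chi_Y^s)\ge\chi_X^u$. Evaluating at $m_Y^\pm$ gives $h\ge\chi_X^u\ge h$. So $m_Y^+=m_X^+=m_Y^-$, a contradiction.

If both are dissipative, then $\min(\chi_X^u,\chi_X^s)=\min(\chi_Y^u,\chi_Y^s)$. Each of $\chi_X^u,\chi_X^s$ is the strict minimum on a nonempty open set, by~\eqref{diss}. On a smaller open set it equals $\chi_Y^u$ or $\chi_Y^s$. These functions are affine, so the equality holds everywhere. Thus $\{\chi_X^u,\chi_X^s\}=\{\chi_Y^u,\chi_Y^s\}$. Either Theorem~\ref{dll} applies, or the SRB measures are swapped. \qed

\section{Second order asymptotic formulae}\label{sec second}

\subsection{Normal form}

Call a periodic point \emph{good} if
$$
\frac23<\frac{\log\lambda}{\log\mu^{-1}}<\frac32
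\qquad\text{and}\qquad \mu^i\lambda^j\neq1\quad\text{for } i,j\ge0,\ 0<i+j\le N_0 .
$$
By Sternberg's theorem~\cite{St,Se}, there are absolute constants $N_0\ge22$ and $r_0\ge23$ with the following property. If $r\ge r_0$, the return map at a good point is linear in a $C^{22}$ chart $(z,w)$ of $\Sigma$, with $L(z,w)=(\mu z,\lambda w)$. We fix these constants and assume $r\ge r_0$ from now on. We scale the chart so that $z=\xi$ and $w=\eta$ on the axes.

By~\eqref{diss} and density of periodic measures, a dissipative flow has good points with $\mu\lambda>1$ and good points with $\mu\lambda<1$.

\begin{lemma}\label{cohom}
If $p$ is good and $\phi\in C^{r-1}$, then $\bar\phi-\bar\phi(p)=f\circ L-f$ near $p$ for a $C^4$ function $f$.
\end{lemma}

\begin{proof}
By non-resonance, we can subtract a polynomial coboundary and obtain a function $g$ whose $22$-jet at $0$ vanishes. Cut it off to have compact support. Let $g_2$ be its Taylor polynomial of degree $10$ in $z$, cut off in $z$, and let $g_1=g-g_2$. The derivatives of order at most $4$ are $O(|z|^7)$ for $g_1$ and $O(|w|^7)$ for $g_2$. Since $\lambda^4\mu^7<1$ and $\mu^{-4}\lambda^{-7}<1$, the series
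$$
f=-\sum_{n\ge0}g_1\circ L^n+\sum_{n\ge1}g_2\circ L^{-n}
$$
converges in $C^4$ near $0$ and satisfies $f\circ L-f=g$.
\end{proof}

\subsection{The expansions}

Write the weak stable leaf through $(0,\eta)$ as $w=h^s(z,\eta)$, and the weak unstable leaf through $(\xi,0)$ as $z=h^u(\xi,w)$. Their slopes on the axes,
$$
c^s(\eta)=\partial_zh^s(0,\eta),\qquad c^u(\xi)=\partial_wh^u(\xi,0),
$$
are $C^1$ functions vanishing at $0$.

At a good point the sequences $x,y,x^2,xy,y^2$ have distinct exponential rates, and all of them dominate $\max(x,y)^3$. Their coefficients in an expansion are therefore unique. We write $\simeq$ for equality up to multiples of $x^2$ and $y^2$ and an error $O(\max(x,y)^3)$.

\begin{proposition}\label{second}
Let $p$ be good and $\phi\in C^{r-1}$. There are functions $A_\phi(\eta)$, $B_\phi(\xi)$ and $B_*(\xi)$ such that
\begin{align}
\Delta_\phi^n&\simeq-x\,\xi A_\phi+y\,\eta B_\phi+xy\,\big(\xi c^sB_\phi-\eta c^uA_\phi\big),\label{e1}\\
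\Delta_{\psi^u}^n&\simeq-x\,\xi (c^s)'+y\,\eta B_*+xy\,\big(\xi c^sB_*-\eta c^u(c^s)'-c^sc^u\big),\label{e2}\\
\nu^+(x\xi,\eta)&\simeq y\,\eta\beta(\xi)+xy\,c^s(\eta)\int_0^\xi s\,d\beta(s).\label{e3}
\end{align}
If $A_\phi\equiv0$, then $\Delta_\phi\in\R\nu^+$. If $B_\phi\equiv0$, then $\Delta_\phi\in\R\nu^-$.
\end{proposition}

When $\mu\lambda>1$, the function $A_\phi$ is the one in Proposition~\ref{first}, and~\eqref{e2} says that $A_{\psi^u}=(c^s)'$.

\begin{proof}
Let $(xz_*,w_*)$ be the chart coordinates of the far corner of $[0,x\xi]\times[0,\eta]$. Its image under $L^{-n}$ is $(z_*,yw_*)$. Hence
\begin{equation}\label{corner}
z_*=h^u(\xi,yw_*),\qquad w_*=h^s(xz_*,\eta).
\end{equation}
Up to $O(\max(x,y)^2)$, this gives $z_*=\xi+y\eta c^u(\xi)$ and $w_*=\eta+x\xi c^s(\eta)$.

By~\eqref{ret} and Lemma~\ref{cohom}, the form $\vartheta=\theta_\phi|_\Sigma-df$ is $L$-invariant. Being continuous, it vanishes on the vectors tangent to the axes. Let $F^s(z,\eta)$ be its integral along the stable curve from $(0,\eta)$ to the point with first coordinate $z$. Define $F^u(\xi,w)$ in the same way along unstable curves. These functions are $C^3$ in $z$ and in $w$ respectively, and
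\begin{equation}\label{FF}
\Delta^n_\phi=F^u(\xi,yw_*)-F^s(xz_*,\eta).
\end{equation}
Taylor's formula gives~\eqref{e1}, with $A_\phi=\partial_zF^s(0,\cdot)$ and $B_\phi=\partial_wF^u(\cdot,0)$.

If $A_\phi\equiv0$, then $\vartheta=0$ at every point of the unstable axis. So $\theta_\phi(S)$ is $C^{1+\eps}$ along this axis, and Proposition~\ref{boot} applies. The claim about $B_\phi$ follows by reversing time.

Next, write the affine coordinate $\ell(\xi,\cdot)$ as a function $\hat\ell(\xi,w)$ of the chart coordinate. The identity $h^s(\mu z,\lambda\eta)=\lambda h^s(z,\eta)$ and continuity give $\partial_\eta h^s(z,0)=1$. Hence $\hat\ell(\xi,w)=w+O(w^2)$. Moreover $\ell(\xi,y\eta)=\hat\ell(\xi,yw_*)$. Inserting this in~\eqref{srb} for $\nu^+(\xi,y\eta)=\nu^+(x\xi,\eta)$ gives~\eqref{e3}.

Finally, differentiate~\eqref{corner} in $\eta$:
$$
\partial_\eta w_*=\frac{\partial_\eta h^s(xz_*,\eta)}{1-xy\,\partial_zh^s(xz_*,\eta)\,\partial_wh^u(\xi,yw_*)} .
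$$
By~\eqref{cross},
$$
\Delta^n_{\psi^u}=-\log\partial_w\hat\ell(\xi,yw_*)-\log\partial_\eta h^s(xz_*,\eta)+\log\big(1-xy\,\partial_zh^s\,\partial_wh^u\big).
$$
The first two terms have the form~\eqref{FF}, with $F^u=-\log\partial_w\hat\ell$ and $F^s=\log\partial_\eta h^s$. If $\sigma(z,w)$ denotes the slope of the stable curves, then
$$
F^s(z,\eta)=\int_0^z\partial_w\sigma\big(z_1,h^s(z_1,\eta)\big)\,dz_1 .
$$
So $F^s$ is $C^3$ in $z$, by the time reversal of Lemma~\ref{leafwise}, and $\partial_zF^s(0,\cdot)=(c^s)'$. The third term is $-xy\,c^sc^u+O(\max(x,y)^3)$. This proves~\eqref{e2}.
\end{proof}

\section{Proofs of the main results}\label{sec proofs}

\subsection{Flows with a Lipschitz strong foliation}

\begin{proposition}\label{one}
Let $X^t$ be dissipative, with $\Delta_1=l\nu^+$ and $l\neq0$. Then $\Delta_{\psi^u}=l_u\nu^+$ with $l_u\ne0$, and~\eqref{rel} holds with $b=0$.
\end{proposition}

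\begin{proof}
Take a good point with $\mu\lambda>1$, and compare~\eqref{e1} with~\eqref{e3}. The coefficients of $x$ and $y$ give $A_1=0$ and $B_1=l\beta$. The coefficient of $xy$ then gives
$$
0=c^s(\eta)\Big(\xi\beta(\xi)-\int_0^\xi s\,d\beta(s)\Big)=c^s(\eta)\int_0^\xi\beta(s)\,ds .
$$
Since $\beta$ is strictly increasing, $c^s\equiv0$. By~\eqref{e2} and Proposition~\ref{first}, $\Delta_{\psi^u}=l_u\nu^+$.

By Lemma~\ref{stokes}, $m^+$ is null-homologous. If $l_u=0$, the same lemma gives $\psi^u=\omega(X)+Xf$, and then $\chi^u(m^+)=0$, which is absurd. So $l_u\neq0$, and $\Delta_{1-a\psi^u}\equiv0$ for $a=l/l_u$. Lemma~\ref{stokes} now gives~\eqref{rel}.
\end{proof}

\subsection{Conjugacies which swap the SRB measures}

\begin{lemma}\label{nonzero}
If $X^t$ is dissipative, $\Delta_{\psi^u}=l_u\nu^+$ and $\Delta_{\psi^s}=l_s\nu^-$, then $l_ul_s\ne0$.
\end{lemma}

\begin{proof}
Suppose that $l_u=0$, so that $\psi^u=\omega(X)+Xf$. Then $\omega(X)$ has positive integral for every invariant probability measure. By~\cite{Sch} the flow has a global section. So $M$ is the mapping torus of an Anosov diffeomorphism of $\mathbb T^2$, and $\dim H^1(M,\R)=1$.

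Also, $m^-$ is not null-homologous. Hence $l_s=0$ and $\psi^s=\omega_1(X)+Xf_1$. Thus $\chi^u$ and $\chi^s$ are proportional, contrary to~\eqref{diss}. The case $l_s=0$ is symmetric.
\end{proof}

\begin{proposition}\label{swap}
Let $X^t$ and $Y^t$ be dissipative, with no Lipschitz strong foliation, and let $\Phi$ swap their SRB measures. Then $\Delta_{\psi^u}=l_u\nu^+$ and $\Delta_{\psi^s}=l_s\nu^-$ with $l_ul_s\ne0$, and~\eqref{rel} holds with $ab\ne0$.
\end{proposition}

\begin{proof}
Objects attached to $Y^t$ carry a tilde. We have $\tilde\mu=\lambda^{-1}$ and $\tilde\lambda=\mu^{-1}$ at all periodic orbits. So $\Phi$ sends good points to good points, and $\tilde x=y$, $\tilde y=x$. In product coordinates $\Phi$ is given by increasing homeomorphisms $\xi\mapsto\tilde\xi$ and $\eta\mapsto\tilde\eta$.

\smallskip\noindent\textbf{Step 1: matching the coefficients.}
Let $p$ be good, and let $(\phi,\tilde\phi)$ be $(1,1)$ or $(\dv X,-\dv Y)$. In both cases $\Delta_\phi^n(\xi,\eta)=\Delta_{\tilde\phi}^n(\tilde\xi,\tilde\eta)$. The coefficients of $x$ and $y$ in~\eqref{e1} give $-\xi A_\phi=\tilde\eta\tilde B$ and $\eta B_\phi=-\tilde\xi\tilde A$. Separating variables, there are constants $k^s,k^u$, depending on $\phi$, such that
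$$
A_\phi=k^s\tilde\eta,\qquad \tilde B=-k^s\xi,\qquad B_\phi=k^u\tilde\xi,\qquad \tilde A=-k^u\eta .
$$
The coefficient of $xy$ now gives
$$
\xi\tilde\xi\,\big(k^uc^s+k^s\tilde c^s\big)=\eta\tilde\eta\,\big(k^sc^u+k^u\tilde c^u\big).
$$
Separating variables again, $k^uc^s+k^s\tilde c^s=K\eta\tilde\eta$ and $k^sc^u+k^u\tilde c^u=K\xi\tilde\xi$ for a constant $K$. Differentiate the first identity in the sense of measures:
$$
\big(k^u(c^s)'(\eta)-K\tilde\eta\big)\,d\eta=\big(K\eta-k^s(\tilde c^s)'(\tilde\eta)\big)\,d\tilde\eta .
$$

Both coefficients are continuous. If the left one is not identically zero, then both are nonzero on some interval. On that interval $\eta\mapsto\tilde\eta$ is a $C^1$ diffeomorphism. The weak stable leaf of every periodic orbit crosses the interval, and weak stable holonomies are $C^1$. It follows that $\lambda=\tilde\lambda$ at every periodic orbit, so $X^t$ is conservative. This is a contradiction. The same argument applies to the second identity. Hence
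\begin{equation}\label{match}
k^u(c^s)'=K\tilde\eta,\qquad k^s(c^u)'=K\tilde\xi .
\end{equation}

For $\phi=1$ we have $k^sk^u\neq0$, by Proposition~\ref{second} and Corollary~\ref{lip}. So there is a number $\kappa=\kappa(p)$ with
\begin{equation}\label{kappa}
(c^s)'=\kappa A_1,\qquad (c^u)'=\kappa B_1 .
\end{equation}
If $\kappa=0$, then $c^s\equiv c^u\equiv0$. Otherwise both slopes are nonzero away from the origin.

\smallskip\noindent\textbf{Step 2: $\kappa$ vanishes at every good point.}
Suppose that $\kappa=\kappa(p)\ne0$. Reversing time if necessary, assume that $\mu\lambda>1$ at $p$.

First, $m^+$ is null-homologous. Indeed $A_{\psi^u-\kappa}=0$ by~\eqref{e2} and~\eqref{kappa}. Proposition~\ref{first} gives $\Delta_{\psi^u}-\kappa\Delta_1=l\nu^+$. If $l=0$, comparing~\eqref{e1} with~\eqref{e2} gives $B_*=\kappa B_1$ and then $c^s(\eta)c^u(\xi)\equiv0$, which is false. So $l\ne0$, and Lemma~\ref{stokes} applies.

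Second, $m^-$ is null-homologous. Take a good point $p'$ with $\mu\lambda<1$. If $\kappa(p')=0$, then $c^u\equiv0$ at $p'$. The time reversals of~\eqref{e2} and of Proposition~\ref{first} give $\Delta_{\psi^s}\in\R\nu^-$. Now compare the time reversals of~\eqref{e2} and~\eqref{e3} at $p$. The coefficient of $y$ is $\pm\eta(c^u)'$ in the first and zero in the second, which contradicts $\kappa(p)\ne0$. So $\kappa(p')\neq0$, and the preceding paragraph applies to the reversed flows at $p'$.

Third, apply~\eqref{match} at $p$ to $\phi=1$ and to $\phi=\dv X$. Since $\kappa\neq0$, it shows that the two pairs $(k^s,k^u)$ are proportional. So for some constant $\kappa_1$ the function $\phi_1=\dv X-\kappa_1$ has $A_{\phi_1}=B_{\phi_1}=0$. By Proposition~\ref{second}, $\Delta_{\phi_1}\in\R\nu^+\cap\R\nu^-=\{0\}$. Therefore $\dv X=\kappa_1+\omega(X)+Xf$. Integrating against the two null-homologous measures gives
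$$
\chi^u(m^+)-\chi^s(m^+)=\kappa_1=\chi^u(m^-)-\chi^s(m^-).
$$
This contradicts~\eqref{diss}.

\smallskip\noindent\textbf{Step 3: conclusion.}
Both slopes vanish at all good points. By~\eqref{e2}, Proposition~\ref{first} and their time reversals, $\Delta_{\psi^u}=l_u\nu^+$ and $\Delta_{\psi^s}=l_s\nu^-$. Lemma~\ref{nonzero} gives $l_ul_s\neq0$.

Take a good point with $\mu\lambda>1$. Since $\nu_X^-=\nu_Y^+$, formula~\eqref{e3} for $Y^t$ gives
$$
-\xi A_{\psi^s}(\eta)=l_s\,\tilde\eta\,\tilde\beta(\tilde\xi).
$$
So $A_{\psi^s}$, like $A_1$, is a nonzero multiple of $\tilde\eta$. Choose $b\ne0$ with $A_{1-b\psi^s}=0$. By Proposition~\ref{first}, $\Delta_{1-b\psi^s}=a\Delta_{\psi^u}$ for some $a$. Lemma~\ref{stokes} gives~\eqref{rel}. Finally $a\neq0$, because $W^u$ is not Lipschitz.
\end{proof}

\subsection{The projective structure}

\begin{proposition}\label{proj}
Assume that $\Delta_{\psi^u}=l_u\nu^+$ with $l_u\ne0$. Then $W^{cs}$ is transversely projective, and $X^t$ is orbit equivalent to a homogeneous flow.

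If $X$ is $C^\infty$, then so is $W^{cs}$. Moreover there is a smooth $\hat\psi>0$, with the same periodic integrals as $\psi^u$, such that $X/\hat\psi$ is $C^\infty$ conjugate to some $H+\rho N$ with $N$ stable.
\end{proposition}

\begin{proof}
In product coordinates at any point, \eqref{srb} and~\eqref{cross} give
$$
\partial_\eta\ell=\exp\Big(-l_u\int_0^\xi\ell\,d\beta\Big).
$$
Use $\beta$ as a coordinate in place of $\xi$. Then $\partial_\beta\partial_\eta\ell=-l_u\,\ell\,\partial_\eta\ell$. Integrating in $\eta$ gives $\partial_\beta\ell=-l_u\ell^2/2$. Since $\ell=\eta$ when $\beta=0$,
\begin{equation}\label{mob}
\ell(\xi,\eta)=\frac{\eta}{1+\frac12l_u\beta(\xi)\,\eta}.
\end{equation}
So weak stable holonomies are M\"obius maps in the affine coordinates. Let $D\colon\widetilde M\to\R\mathrm P^1$ be the developing map of this transverse projective structure, on the universal cover. It is equivariant under a representation of $\pi_1M$ in $\PSL_2(\R)$. If $X$ is $C^\infty$, then $D$ is uniformly smooth along both $W^u$ and $W^{cs}$. By Journ\'e's lemma~\cite{Jo} it is $C^\infty$.

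On the leaf $W^u(q)$, the map $D$ is a M\"obius function of the affine coordinate. Let $D_\infty(q)\ne D(q)$ be its value at infinity. This is constant on weak unstable leaves. In the projective chart $\eta$, it equals $-2/(l_u\beta(\xi))$ by~\eqref{mob}. Hence it is continuous, and locally injective in $\xi$.

Choose a smooth vector field $V$, positively transverse to $E^{cs}$, which the flow expands modulo $E^{cs}$ at a positive rate $\hat\psi$. For instance, approximate a suitable multiple of $U$ in the $C^1$ topology. Let $\Psi(q)$ be the element $g\in\PSL_2(\R)$ such that
$$
g(0)=D(q),\qquad g(\infty)=D_\infty(q),\qquad g'(0)=dD(V(q)).
$$
Put $h_t(\eta)=e^{-t}\eta$ and $Z=X/\hat\psi$. The map $\Psi$ is equivariant and satisfies $\Psi(Z^tq)=\Psi(q)h_t$. It is continuous and locally injective, hence a local homeomorphism. The pullback of a left-invariant metric descends to the compact manifold $M$, so it is complete. Therefore $\Psi$ is a covering. It induces a homeomorphism $M\to\Gamma\backslash\widetilde{\PSL}_2(\R)$ which conjugates $Z$ to $H$.

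Now let $X$ be $C^\infty$. Then $\hat\psi$ is smooth, and so is the submersion $P(q)=(D(q),dD(V(q)))$. The maps $n_s(\eta)=\eta/(1+s\eta)$ form the stable horocycle group, and $P(q)$ is the coset of $\Psi(q)$ modulo this group. Let $S_1$ be a smooth nonvanishing vector field on $M$ tangent to the fibers of $P$. We have
$$
\Psi(S_1^tq)=\Psi(q)\,n_{\sigma(q,t)},
$$
where $\sigma(q,1)$ never vanishes, because the lift of $\Psi$ to $\widetilde{\PSL}_2(\R)$ is injective.

Using a partition of unity, choose a uniformly small continuous function $f$ on $M$ such that $\Psi_0=\Psi\,n_f$ is smooth. The corresponding cocycle $\sigma_0$ is smooth, and $\sigma_0(q,1)$ still never vanishes. Put
$$
\Psi_1(q)=\Psi_0(q)\,n_{\bar\sigma(q)},\qquad \bar\sigma(q)=\int_0^1\sigma_0(q,t)\,dt .
$$
This smooth map covers $P$, and its derivative along $S_1$ is $\sigma_0(\cdot,1)N$. So it is a local diffeomorphism. The induced map on $M$ is homotopic to a homeomorphism, hence is a diffeomorphism. Since $\Psi_1$ covers $P$, it sends $Z$ to a vector field $H+\rho N$.
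\end{proof}

\subsection{Proof of Theorem~\ref{D}}

Assume that $W^s$ is Lipschitz, so that $\Delta_1=l\nu^+$. If $l=0$, the flow is a constant roof suspension. Assume $l\ne0$.

Suppose that the flow is conservative. The invariant volume is smooth~\cite{LMM}, so $d\theta_1=l\,\iota_Xm^+$ is smooth. Thus $\theta_1=\theta+df$ with $\theta$ smooth and $f\in C^1$. Since $Xf=1-\theta(X)$ is smooth, $f$ is smooth by~\cite{LMM}. So $\theta_1$ is an invariant contact form.

Suppose that the flow is dissipative. Propositions~\ref{one} and~\ref{proj} and Lemma~\ref{stokes} give $1=a\hat\psi+\omega(X)+Xf$. Again $f$ is smooth, and we absorb $df$ into $\omega$. For $Z=X/\hat\psi$ this reads $X=Z/(a+\omega(Z))$. Hence the flow is horocyclic with $N$ stable.

Conversely, for contact flows and constant roof suspensions, $E^s=E^{cs}\cap\ker\theta_1$ is $C^1$. Let $Z=H+\rho N$ be Anosov, with $N$ stable for $H$. The flow of $Z$ preserves $\R N$ and contracts no vector modulo $N$, so $E^s_Z=\R N$. Let $\theta_H$ be the contact form of $H$. The form $a\theta_H+\omega$ is closed on weak stable leaves and equals $1$ on $X=Z/(a+\omega(Z))$. Its kernel in $E^{cs}$ is therefore invariant under $X^t$ and equals $E^s_X$. This line field is smooth. \qed

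\subsection{Proofs of Theorem~\ref{A} and of necessity in Theorem~\ref{C}}

Assume that $\Phi$ is not $C^{r_*}$. If one flow is a constant roof suspension, then $\Delta_1\equiv0$, so both are. In that case~\eqref{rel} holds with $a=b=0$. Otherwise, apply Theorem~\ref{E}.

In its first alternative, $\Phi$ swaps the SRB measures and the flows are dissipative. Apply Proposition~\ref{swap} to each flow, and then Proposition~\ref{proj} in both time directions. This proves Theorem~\ref{A} in this case. If $r=\infty$, both flows are of the third type.

In the second alternative, Theorem~\ref{grh} shows that one flow is dissipative. Up to exchanging the flows and reversing time, it is $X^t$, and $\Delta_1=l\nu_X^+$. So $X^t$ satisfies the conclusion of Proposition~\ref{one}. If $Y^t$ is dissipative, the same holds for $Y^t$ or for $Y^{-t}$. If $Y^t$ is conservative, then $m_Y^+=m_X^+$, so $\chi_Y^u\equiv\chi_X^u$, and that conclusion passes to $Y^t$ through $\Phi$. In all cases~\eqref{rel} holds for both flows, and Proposition~\ref{proj} gives the orbit equivalence. If $r=\infty$, the proof of Theorem~\ref{D} shows that both flows are horocyclic. \qed

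\subsection{Proof of Corollary~\ref{B}}

The first item follows from Theorem~\ref{A} on a finite cover, since compact quotients of $\widetilde{\PSL}_2(\R)$ are Seifert fibered.

For the second, note that~\eqref{rel} descends from a regular finite cover by averaging $\omega$, with multipliers taken in absolute value. Consider the flows for which the three functions $T_\gamma$, $\log|\lambda_\gamma|$, $\log|\mu_\gamma|$ of $\gamma$ are linearly independent modulo $H^1(M,\R)$. These flows are rigid by Theorem~\ref{A}. Independence is detected on finitely many periodic orbits, so it is a $C^1$-open condition. It is $C^\infty$-dense because the periods and multipliers of $\dim H^1(M,\R)+3$ given orbits can be perturbed independently. \qed

\section{Examples}\label{sec ex}

We complete the proof of Theorem~\ref{C}. Recall that an orbit equivalence which preserves all periods can be adjusted along orbits to a conjugacy~\cite[Theorem~19.2.9]{KH}. A constant roof suspension is not rigid: perturb the base map so as to change one multiplier.

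\subsection{Horocyclic flows}\label{sec horo}

We use the perturbation of~\cite[Section~9.1]{GLRH}. Up to reversing time, $Z=H+\rho N$ with $N$ stable. Choose a small smooth function $\rho_1$ which vanishes on a periodic orbit of $Z$ and such that $N\rho_1$ has nonzero integral over it. Then $Z_1=Z+\rho_1N$ has a different stable multiplier on this orbit.

Both flows contract $N$ exponentially. So $Z^t\circ Z_1^{-t}$ and its inverse converge uniformly as $t\to+\infty$. The limit is a conjugacy homotopic to the identity. It matches the periods $aT_\gamma+\int_\gamma\omega$ of $Z/(a+\omega(Z))$ and $Z_1/(a+\omega(Z_1))$. These two flows are therefore conjugate, by a map which is not $C^1$.

\subsection{Quasi-Fuchsian flows}

Let $X^t$ be quasi-Fuchsian. Its weak holonomies are smooth, so~\eqref{cross} gives $|\Delta_{\psi^u}(I\times J)|\le C|J|$. By Proposition~\ref{boot}, time reversal and Lemma~\ref{nonzero}, $\Delta_{\psi^u}=l_u\nu^+$ and $\Delta_{\psi^s}=l_s\nu^-$ with $l_ul_s\ne0$. Proposition~\ref{proj} applies in both time directions. It provides smooth positive functions $\hat\psi^u,\hat\psi^s$ with periodic integrals $\log\lambda_\gamma$ and $-\log\mu_\gamma$.

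For $a,b>0$, the time change $X/(a\hat\psi^u+b\hat\psi^s)$ satisfies~\eqref{rel}. So the third type is nonempty. For any flow of this type, $\Delta_1=al_u\nu^++bl_s\nu^-$. By Corollary~\ref{lip}, neither strong foliation is Lipschitz. The first two types have a Lipschitz strong foliation and live on different manifolds, so the three types are mutually exclusive.

Assume now that $X^t$ satisfies~\eqref{rel}. The numbers $\log\lambda_\gamma$ and $-\log\mu_\gamma$ are the translation lengths of $\gamma$ in the two projective holonomy representations. They depend only on the free homotopy class of the unoriented loop.

Right multiplication by a lift of $\eta\mapsto-1/\eta$ reverses the homogeneous flow and is homotopic to the identity. Transport it to $M$ by the orbit equivalence of Proposition~\ref{proj}. We get an orbit equivalence $\iota$ from $X^t$ to $X^{-t}$. With the orientation given by $X$, the orbit $\iota\gamma$ is freely homotopic to $\gamma^{-1}$. Hence the smooth function $\phi=a\hat\psi^u+b\hat\psi^s-\omega(X)$ satisfies
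$$
\int_{\iota\gamma}\phi\,dt=T_\gamma\ge\delta\,T_{\iota\gamma}
$$
for some $\delta>0$. Replacing $\phi$ by a long time average, we may assume that $\phi>0$.

Put $Y=-X/\phi$. Then $\iota$ is an orbit equivalence from $X^t$ to $Y^t$ which preserves periods, so it yields a conjugacy. The unstable multiplier of $Y^t$ on $\iota\gamma$ is $\mu_\gamma^{-1}$. Since $X^t$ is dissipative, this conjugacy is not $C^1$. The proof of Theorem~\ref{C} is complete. \qed

\subsection{A non-transitive example}\label{sec nt}

Near its attractor, the Franks--Williams flow~\cite{FW} is the constant roof suspension of a DA diffeomorphism whose stable foliation is linear. So $E^s$ is spanned there by a smooth vector field $S$. Choose $\rho_1$ as in Section~\ref{sec horo}, supported near a periodic orbit of the attractor. The same argument shows that $X$ and $X+\rho_1S$ are conjugate by a map which is not $C^1$. This flow is neither a suspension nor orbit equivalent to a homogeneous flow. Hence Theorem~\ref{A} fails without transitivity.

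\end{document}
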